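\documentclass[11pt,a4paper]{amsart}
\numberwithin{equation}{section}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.1cm]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Floating Bodies of Prescribed Density]
{Floating Bodies of Prescribed Density in Two-Dimensional Space Forms:\\
elasticae and Diophantine closing conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study Ulam's floating body problem in dimension two when the density
is given in advance. The bodies are bounded by rotating traveling waves
of the modified Korteweg--de Vries equation, and one family of curvature
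profiles serves the plane, the sphere and the hyperbolic plane.

In the Euclidean plane, for almost every density there are infinitely many
noncircular real-analytic star-shaped bodies that float in every position
and meet each water line in a single segment. They can be chosen centrally
symmetric and arbitrarily $C^1$-close to the disc. This cannot be extended
to all densities: the disc is $C^1$-isolated whenever its submerged arc is
a rational fraction, other than one half, of its perimeter. A Diophantine
criterion separates the two behaviors. In the sphere and the hyperbolic
plane there are no exceptions. At every density, every convex disc is a
smooth limit of noncircular strictly convex floating bodies.
\end{abstract}

\maketitle

\section{Introduction}

Problem~19 of the Scottish Book~\cite{Scottish} asks whether a homogeneous
solid that floats in every position must be a ball. For a long horizontal
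log this is a question about a plane region. Auerbach~\cite{Auerbach}
found noncircular regions of density $1/2$. Wegner~\cite{Wegner1,Wegner2}
found one-parameter families at other densities, and Bor, Levi, Perline
and Tabachnikov~\cite{BLPT} identified their boundaries with buckled
rings, the rotating solutions of the planar filament flow. In these
families the density is an output of the construction, and it varies
little along each family. For a density other than $1/2$ that is chosen
beforehand, the problem has remained open; see~\cite{MMR} for its
recent status.

We study this problem on the simply connected surface $\Sigma_\kappa$
of constant curvature $\kappa$. An annulus floats in every position for
a trivial reason, so we consider regions bounded by one simple closed
curve. As in the work of Auerbach and Wegner, our examples also satisfy
the \emph{two-point condition}: every water line crosses the boundary
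transversally in exactly two points.

Our method is taken from Kobayashi's construction of closed Legendrian
relative equilibria~\cite{Kobayashi}. There the curvature solves the
equation
\begin{equation}\label{eq:elastica}
 \ddot k+\tfrac12k^3+\lambda k=\mathrm{const},
\end{equation}
which has the same form on every $\Sigma_\kappa$. A rational turn per
curvature period closes the curve, and a second scalar condition, the
vanishing of a holonomy, is then imposed separately. Areas are read off
from the Killing field, and prescribed values are reached by continuity
along the resulting graph. We follow this scheme. The holonomy is
replaced by the angle between the two curves traced by the ends of a
moving water line.

Which densities does the scheme reach? In the plane, write a density
$\rho<1/2$ as
\begin{equation}\label{eq:rho0}
 \rho=\rho_0(\theta_\rho),\qquad
 \rho_0(\theta)=\frac{\theta-\sin\theta\cos\theta}{\pi},\qquad
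 0<\theta_\rho<\frac\pi2 .
\end{equation}
Thus $2\theta_\rho$ is the submerged arc of the unit disc. The densities
$\rho$ and $1-\rho$ have the same solutions. We show that, for large $p$,
a ring with $p$ lobes and slope amplitude $\beta$ floats at
\[
 \theta_\rho\approx\theta_*-\frac{\cot\theta_*}{p^2}
 \Bigl(1+\frac{\beta^2}8\Bigr),\qquad \theta_*=\frac{(2j+1)\pi}{2p}.
\]
Each pair $(p,j)$ therefore covers a window of length of order $p^{-2}$
beside a fraction of denominator $2p$. This is the critical scale of
Diophantine approximation. Accordingly, let $\Lambda(\theta)$ be the set
of finite limits of
\begin{equation}\label{eq:Lambda}
 p^2\tan\theta\,\Bigl(\frac{(2j+1)\pi}{2p}-\theta\Bigr)
\end{equation}
along sequences of integer pairs $(p,j)$ with $p\to\infty$.

\begin{maintheorem}[The Euclidean plane]\label{thm:main-flat}
Let $0<\rho<1/2$ and $\theta=\theta_\rho$.
\begin{enumerate}
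\item Suppose that $\Lambda(\theta)$ meets $(1,1+\delta)$ for every
$\delta>0$. Then infinitely many pairwise nonsimilar noncircular bodies
float in every position at density $\rho$. They are real analytic and
star-shaped, satisfy the two-point condition, and can be chosen to
converge to the disc in $C^1$.
\item The hypothesis of \textup{(1)} holds for a residual set of
densities of full measure. On such a set the bodies can in addition be
given rotational symmetry of any prescribed order.
\item Suppose that $1\notin\Lambda(\theta)$ and that
$\tan n\theta\ne n\tan\theta$ for all $n\ge2$. Then every body that is
sufficiently $C^1$-close to a disc and floats in every position at density
$\rho$ is a disc. This applies whenever $\theta/\pi$ is rational, for
instance to $\rho=\frac14-\frac1{2\pi}$.
\end{enumerate}
\end{maintheorem}

Part~(1) is Theorem~\ref{thm:prescribed}, part~(2) is
Lemma~\ref{lem:almost-every} with the same theorem, and part~(3) is
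Theorem~\ref{thm:isolated} with Corollary~\ref{cor:rational}.
The bodies constructed in part~(1) are not convex.

On a curved surface the size of the body is a second continuous parameter.
It does not move the resonant angles, but it does change the density.
This removes both the exceptional densities and the loss of convexity.

\begin{maintheorem}[The sphere and the hyperbolic plane]
\label{thm:main-curved}
Let $D$ be a geodesic disc in the hyperbolic plane, or a geodesic disc
smaller than a hemisphere in the sphere. For every $\rho\in(0,1)$, the
disc $D$ is a $C^\infty$ limit of noncircular, real-analytic, strictly
convex bodies that float in every position at density exactly $\rho$.
\end{maintheorem}

This is Theorem~\ref{thm:curved}. The meaning of flotation on a curved
surface is fixed in Section~\ref{sec:models}.

\medskip\noindent\emph{Related work.}
The Euclidean curves used here are Wegner's, and he also considered their
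limit as $p\to\infty$~\cite{Wegner3}. What is new in the plane is the
expansion of their density, its metric consequence, and the converse in
part~(3). The reduction of flotation to a moving chord is classical
\cite{Auerbach}.Tabachnikov~\cite{Tabachnikov} asked which values the \emph{perimetral
density}, the submerged fraction of the boundary, can take, and proposed
the study of such curves on the sphere and the hyperbolic plane. He also
showed that $\tan n\theta=n\tan\theta$ governs the infinitesimal
deformations of the circle. Cyr~\cite{Cyr} excluded rational solutions of
this equation. Global rigidity is known for a few perimetral densities,
among them $1/3$ and $1/4$ \cite{BMO,Tabachnikov}, $1/6$ \cite{AKZ1}, and,
under central symmetry, $1/8$ and $3/8$ \cite{AKZ2}; see~\cite{AK} for the
pentagonal case. Those results fix the submerged arc, whereas
Theorem~\ref{thm:main-flat} fixes the submerged area, as Ulam's problem
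does. In dimensions three and higher, Ryabogin~\cite{Ryabogin}
constructed convex counterexamples of density $1/2$.

\medskip\noindent\emph{Notation.}
We write $J$ for rotation through $\pi/2$ and identify $\Sigma_0$ with
$\mathbb C$. The function $S$ solves $S''+\kappa S=0$ with $S(0)=0$ and
$S'(0)=1$, and $C=S'$. A dot is a derivative in $u$. The mean of a periodic
function is $\av{\,\cdot\,}$, and $|K|$ is the area of $K$. The complete
elliptic integrals of the first and second kinds are $\mathbb K$ and
$\mathbb E$.

\section{Floating bodies and moving chords}

\subsection{Models, centroids and water lines}\label{sec:models}

A \emph{body} $K\subset\Sigma_\kappa$ is a compact region bounded by a
simple closed $C^1$ curve. For $\kappa>0$ it is required to lie in an open
hemisphere. For $\kappa\ne0$ we realize $\Sigma_\kappa$ in the quadric
$x\cdot x=1/\kappa$ of Euclidean or Minkowski $3$-space. The centroid of
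a region is then the radial projection of its moment $\int x\,dA$, as
in~\cite{Galperin}.

An oriented geodesic is a \emph{water line} for the density $\rho$ if the
part of $K$ on its right, the \emph{cap}, has area $\rho|K|$. We say that
$K$ \emph{floats in every position} at density $\rho$ if, for each water
line, the centroids of $K$ and of the cap lie on one geodesic perpendicular
to that line. For $\kappa=0$ this is the Archimedean condition. Moments
are additive, so reversing the water lines exchanges $\rho$ and $1-\rho$.

\subsection{The moving chord}

Let $\tau>0$ with $\tau^2+\kappa>0$, and define the half-length $\ell$ by
$S(\ell)=(\tau^2+\kappa)^{-1/2}$ and $C(\ell)=\tau S(\ell)$. Given a
function $\alpha(u)$ with values in $(0,\pi)$, move a point $m$ and a unit
vector $e$ at $m$ by
\begin{equation}\label{eq:chord}
 \dot m=\cos\alpha\,e,\qquad \nabla_ue=\omega Je,\qquad
 \omega=\frac{\sin\alpha}{S(\ell)} .
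\end{equation}
The \emph{chord} at time $u$ consists of the points $x_t=\exp_m(te)$ with
$|t|\le\ell$. Its ends are $\gamma_\pm=x_{\pm\ell}$.

\begin{lemma}[Curvature of the two ends]\label{lem:ends}
For smooth $\alpha$, the curves $\gamma_\pm$ have unit speed and geodesic
curvature
\begin{equation}\label{eq:kpm}
 k_\pm=\tau\sin\alpha\pm\dot\alpha .
\end{equation}
\end{lemma}

\begin{proof}
Put $e_t=\partial_tx_t$. The velocity of $x_t$ is the Jacobi field with
initial value $\cos\alpha\,e$ and initial derivative $\omega Je$. Hence
\begin{equation}\label{eq:jacobi}
 \dot x_t=\cos\alpha\,e_t+\omega S(t)Je_t,\qquad
 \nabla_ue_t=\omega C(t)Je_t .
\end{equation}
At $t=\pm\ell$ the velocity is $e_t$ rotated through $\pm\alpha$, and
$e_t$ itself turns at the rate $\omega C(\ell)=\tau\sin\alpha$.
\end{proof}

In the plane, \eqref{eq:kpm} appears in \cite[Section~2]{Tabachnikov}.
For us it matters that $\kappa$ does not occur in it.

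\begin{proposition}[Flotation from a closed chord motion]
\label{prop:floats}
Suppose that $\gamma_-$ is the positively oriented boundary of a body $K$,
of length $L$, and that $\gamma_+(u)=\gamma_-(u+\sigma)$ for a constant
$\sigma\in(0,L)$. Suppose that the shift $u\mapsto u+L/p$ rotates the
chord through $2\pi/p$ about a point $o$, where $p\ge3$. Assume that
either $K$ is strictly convex, or $\kappa=0$ and the line of each chord
crosses $\partial K$ transversally at its two ends only. Then the chords
span all the water lines for one density, and $K$ floats in every position
at that density.
\end{proposition}

\begin{proof}
Let $A(u)$ and $b(u)$ be the area and moment of the cap, which is bounded
by the chord and $\gamma_-([u,u+\sigma])$. For $\kappa=0$ take $o$ as the
origin. We have $x_t=C(t)m+S(t)e$, and by \eqref{eq:jacobi} this point
moves out of the cap with normal speed $\omega S(t)$. Therefore
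\[
 \dot A=\omega\int_{-\ell}^{\ell}S\,dt=0,\qquad
 \dot b=\omega\,\mathcal I\,e,\qquad
 \mathcal I=\int_{-\ell}^{\ell}S^2\,dt .
\]
The ambient derivative of $Je$ is $-\omega e$, so $b+\mathcal I\,Je$ is a
constant vector. This vector and the moment of $K$ are both fixed by the
rotation about $o$. They are thus multiples of $o$ if $\kappa\ne0$, and
zero if $\kappa=0$. Consequently both centroids lie on a geodesic through
$o$ perpendicular to the line of the chord.

There are no other water lines. In the plane there is just one in each
direction, and the chord turns through every direction because $\omega>0$.
For a strictly convex body, just one water line enters $K$ at each
boundary point.
\end{proof}

\begin{lemma}[The converse in the plane]\label{lem:converse}
Let $K\subset\mathbb C$ float in every position and satisfy the two-point
condition. Parametrize $\partial K$ by arclength as $\gamma(s)$. Then there
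is a constant $\theta$ such that the water lines join $\gamma(s-\theta)$ to
$\gamma(s+\theta)$. These chords have a constant length $2\ell$ and satisfy
\eqref{eq:chord} with $u=s$ and a continuous function $\alpha$.
\end{lemma}

\begin{proof}
By transversality, the midpoint $m$ and half-length $\ell$ of the water
line of direction $e=e^{i\varphi}$ are $C^1$ functions of $\varphi$. The
point $m+te$ has normal velocity $m_\varphi\cdot ie+t$. The area of the
cap is constant, so $m_\varphi\cdot ie=0$, and its moment then satisfies
$b_\varphi=\frac23\ell^3e$. Equilibrium means that
$b=\mathrm{const}-\mathcal I(\varphi)\,ie$ for some function $\mathcal I$.
Differentiating gives $\mathcal I_\varphi=0$ and
$\mathcal I=\frac23\ell^3$, so $\ell$ is constant. The ends now have
velocities $(m_\varphi\cdot e)\,e\pm\ell\,ie$. These have the same nonzero
length, so the arc between the ends is constant. Passing to arclength
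gives \eqref{eq:chord}.
\end{proof}

\section{Traveling waves, monodromy and closed floating bodies}

We first choose $\alpha$ so that the two ends of the chord trace congruent
curves. Two closing conditions then make these curves closed and equal.
We solve them on the flat surface and on the curved ones in turn.

\subsection{The angle equation}

For parameters $\tau\in\mathbb R$, $a\in(0,\pi)$ and $\beta$, let $\alpha$
solve
\begin{equation}\label{eq:angle}
 \ddot\alpha=-\sin(\alpha-a)+\tau^2\sin\alpha\,(\cos\alpha-\cos a),
 \qquad \alpha(0)=a,\quad\dot\alpha(0)=\beta .
\end{equation}
The equilibrium $\alpha=a$ is a center with frequency
$\Omega=(1+\tau^2\sin^2a)^{1/2}$. An equation of this type with $a=\pi/2$
occurs in \cite[Section~6]{Tabachnikov}.

\begin{proposition}[The two curvatures differ by a shift]\label{prop:shift}
Let $(\tau,a)$ range over a compact set and let $|\beta|$ be small. Then
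$\alpha$ has a period $T$ that is real analytic in $(\tau,a,\beta)$, and
$k_+$ and $k_-$ solve the same equation \eqref{eq:elastica}. There are
real-analytic functions $u_\pm$ of $(\tau,a,\beta)$ such that, for every
integer $j$,
\begin{equation}\label{eq:shift}
 k_+(u)=k_-(u+\sigma),\qquad \sigma=\bigl(j+\tfrac12\bigr)T+u_--u_+ .
\end{equation}
For $\beta\ne0$ the least period of $k_\pm$ is $T$. Moreover,
$u_\pm=\pm\tau\cos a+O(\tau^2)$, and at $\beta=0$
\begin{equation}\label{eq:linear}
 T=\frac{2\pi}{\Omega},\qquad
 u_\pm=\pm\frac1\Omega\arctan\frac{\tau\cos a}{\Omega}.
\end{equation}
\end{proposition}

\begin{proof}
Write $\alpha=a+\beta\zeta$. Then $\zeta$ is analytic in $u$ and the
parameters, and equals $\Omega^{-1}\sin\Omega u$ at $\beta=0$. The energy
is conserved, so $\zeta$ is periodic. Its period is a simple zero of
$\zeta$ and hence is analytic.

Put $Q=(1+\tau^2)\cos a$ and
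\[
 X=\sin a\cos\alpha-Q\sin\alpha,\qquad Y=\sin a\sin\alpha+Q\cos\alpha .
\]
Then $\ddot\alpha=\tau^2\sin\alpha\cos\alpha+X$. For either $k=k_\pm$, the
energy is
\[
 E=\tfrac12\dot\alpha^2-\tfrac12\tau^2\sin^2\alpha-Y
  =\tfrac12k^2-\tau k\sin\alpha-Y .
\]
Also $\pm\dot k=\tau k\cos\alpha+X$. Differentiate this, using
$\dot X=-Y\dot\alpha$, $\pm\dot\alpha=k-\tau\sin\alpha$ and
$X\cos\alpha+Y\sin\alpha=\sin a$. The result is
\[
 \ddot k=\tau^2k+\tau\sin a-k\,(\tau k\sin\alpha+Y)
        =-\tfrac12k^3+(E+\tau^2)k+\tau\sin a ,
\]
which is \eqref{eq:elastica}.

At $\beta=0$ the function
$\dot k_\pm/\beta=\tau\cos\alpha\,\dot\zeta\pm\ddot\zeta$ equals
$\tau\cos a\cos\Omega u\mp\Omega\sin\Omega u$. For small $\beta$ it
therefore has exactly two zeros in each period, both simple. Let $u_\pm$
be the zero that continues the value in \eqref{eq:linear}. At $\tau=0$ it
is $u=0$, and implicit differentiation there gives
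$\partial_\tau u_\pm=\pm\cos a$.

Let $\beta>0$. Then $k_+$ has its maximum at $u_+$, and $k_-$ has its
minimum at $u_-$. A solution of \eqref{eq:elastica} is even about each
critical point, so the maximum of $k_-$ is at $u_-+T/2$. Finally,
$\alpha$ is even about a zero $u_1$ of $\dot\alpha$, so
$k_+(2u_1-u)=k_-(u)$ and the two maxima are equal. Uniqueness for
\eqref{eq:elastica} gives \eqref{eq:shift}. For $\beta<0$ exchange maxima
and minima.
\end{proof}

\subsection{Space-form monodromy}\label{sec:monodromy}

Insert this $\alpha$ in \eqref{eq:chord} and fix $j$. By periodicity and
by \eqref{eq:shift}, there are orientation-preserving isometries
$\mathcal M$ and $\mathcal G$ of $\Sigma_\kappa$ with
\[
 \gamma_\pm(u+T)=\mathcal M\gamma_\pm(u),\qquad
 \gamma_+(u)=\mathcal G\gamma_-(u+\sigma).
\]
Computing $\gamma_+(u+T)$ in two ways shows that they commute. If
$\mathcal M$ is a rotation about a point $o$ through an angle
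$\Theta\in(0,\pi)$, then $\mathcal G$ is therefore a rotation about $o$,
through an angle $\Phi$. The \emph{closing conditions} are
\begin{equation}\label{eq:closing}
 \Theta=\frac{2\pi}p,\qquad \Phi=0 .
\end{equation}
The first closes the motion after $p$ periods. The second says that both
ends of the chord run along the same curve.

\subsection{Closed floating bodies in the Euclidean plane}

Let $\kappa=0$, so that $\ell=1/\tau$, $e=e^{i\varphi}$ and
$\dot\varphi=\tau\sin\alpha$. Put
\[
 W=\cos a-\tau^2(\cos\alpha-\cos a),\qquad
 U=W\cos\alpha+\sin a\sin\alpha .
\]
Then $\ddot\alpha=\sin a\cos\alpha-W\sin\alpha$ and
$\dot W=\tau^2\dot\alpha\sin\alpha$. It follows by differentiation that
\begin{equation}\label{eq:explicit}
 \gamma_\pm=\frac{\tau\dot\alpha\pm\sin a-iW}{\tau\sin a}\,e^{i\varphi}
\end{equation}
has velocity $e^{i(\varphi\pm\alpha)}$. Since
$\gamma_+-\gamma_-=2\ell e$, this solves \eqref{eq:chord}. It is the
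Killing-field reconstruction of~\cite{Kobayashi}, written in terms of
$\alpha$. It gives
\begin{equation}\label{eq:dets}
 \det(\gamma_-,\dot\gamma_-)=\frac{U-\tau\dot\alpha\sin\alpha}{\tau\sin a},
 \qquad
 \det(\gamma_-,\gamma_+)=\frac{2W}{\tau^2\sin a}.
\end{equation}
The monodromy is the rotation about the origin through
$\Theta=\tau T\av{\sin\alpha}$. Comparing tangent angles gives
$\varphi(u)+\alpha(u)=\Phi+\varphi(u+\sigma)-\alpha(u+\sigma)$. Since
$\varphi-\Theta u/T$ is periodic, averaging yields
$\Phi=2\av\alpha-\sigma\Theta/T$. With
\[
 \theta=\av\alpha,\qquad \epsilon=\frac1p,\qquad
 \theta_*=\frac{(2j+1)\pi}{2p},
\]
the closing conditions become
\begin{equation}\label{eq:flat-closing}
 \tau T\av{\sin\alpha}=2\pi\epsilon,\qquad
 \theta=\theta_*+\frac{\pi\epsilon}{T}(u_--u_+).
\end{equation}
When they hold, the perimetral density $\sigma/(pT)$ equals $\theta/\pi$.
The next lemma will compare it with the density.

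\begin{lemma}[The area defect]\label{lem:defect}
The function
\[
 \Xi(\tau,a,\beta)=\sin\theta\cos\theta
 -\frac{\av W\av{\sin\alpha}}{\av U}
\]
is $\tau^2\beta^3$ times a real-analytic function.
\end{lemma}

\begin{proof}
Put $z=\alpha-a$, $s=\sin a$ and $c=\cos a$. The function $\Xi$ is analytic
for small $\beta$ and even in $\tau$. At $\tau=0$ the pendulum $z$
oscillates symmetrically. Then $\theta=a$, $\av W=c$,
$\av{\sin\alpha}=s\av{\cos z}$ and $\av U=\av{\cos z}$, so $\Xi=0$.

It remains to show that $\Xi=O(\beta^3)$ for each $\tau$. Let
$\bar z=\av z$ and $q=\av{z^2}$, and compute modulo $O(\beta^3)$. The
mean of \eqref{eq:angle} is
\begin{equation}\label{eq:mean}
 \bar z+\tau^2\bigl(s^2\bar z+\tfrac32scq\bigr)=0 .
\end{equation}
In particular $\bar z=O(\beta^2)$. Since
$U=\cos z-\tau^2\cos\alpha\,(\cos\alpha-c)$, we obtain
\begin{gather*}
 \av W=c+\tau^2\bigl(s\bar z+\tfrac12cq\bigr),\qquad
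 \av{\sin\alpha}=s+c\bar z-\tfrac12sq,\\
 \av U=1-\tfrac12q+\tau^2\bigl(sc\bar z+\tfrac12c^2q-s^2q\bigr).
\end{gather*}
These expansions and \eqref{eq:mean} give
\[
 \frac{\av W\av{\sin\alpha}}{\av U}
 =sc+c^2\bar z+\tau^2s^2\bigl(s^2\bar z+\tfrac32scq\bigr)
 =sc+(c^2-s^2)\bar z .
\]
The right side is the expansion of $\sin\theta\cos\theta$ at
$\theta=a+\bar z$.
\end{proof}

\begin{proposition}[The density window]\label{prop:window}
Let $I\subset(0,\pi/2)$ be a compact interval. There are $\beta_0>0$ and
$p_0$ such that for $p\ge p_0$, $\theta_*\in I$ and $0\le\beta\le\beta_0$
there is a body $K_{p,j}(\beta)$ with the following properties.
\begin{enumerate}
\item It is real analytic and star-shaped, floats in every position, and
satisfies the two-point condition. At perimeter $2\pi$ its boundary is
within $O(\beta)$ of the unit circle in $C^1$. For $\beta>0$ its group of
rotational symmetries has order exactly $p$.
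\item Its perimetral density $\theta/\pi$ and its density $\rho$ are
continuous in $\beta$. Uniformly in $\beta$ and $\theta_*$,
\begin{align}
 \theta&=\theta_*-\frac{\cot\theta_*}{p^2}\,f(\beta)+O(p^{-3}),
 \label{eq:window-arc}\\
 \theta_\rho&=\theta_*-\frac{\cot\theta_*}{p^2}\,g(\beta,\theta_*)
 +O(p^{-3}),\label{eq:window}
\end{align}
where $f$ and $g$ are analytic and both equal $1+\beta^2/8+O(\beta^3)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Regard $\epsilon$ and $\theta_*$ as independent real parameters in
\eqref{eq:flat-closing}. At $\tau=0$ the angle $z=\alpha-a$ is a pendulum
with elliptic parameter $\beta^2/4$. Its period is $T_0=4\mathbb K$, and
the mean of $\cos z$ is $c_0=2\mathbb E/\mathbb K-1$, which is positive
for small $\beta$. For $\epsilon=0$ the equations are solved by
$(\tau,a)=(0,\theta_*)$. Their Jacobian in $(\tau,a)$ at this point is
diagonal, with entries $T_0c_0\sin\theta_*$ and $1$. The analytic implicit
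function theorem and compactness give a solution for all small $\epsilon$,
and it satisfies
\[
 \tau=\frac{2\pi\epsilon}{T_0c_0\sin\theta_*}+O(\epsilon^2),\qquad
 a=\theta_*+O(\epsilon^2).
\]
Insert this and $u_--u_+=-2\tau\cos a+O(\tau^2)$ in the second equation.
We get \eqref{eq:window-arc} with
\begin{equation}\label{eq:f}
 f(\beta)=\frac{4\pi^2}{T_0^2c_0}
 =\frac{\pi^2}{4\mathbb K\,(2\mathbb E-\mathbb K)}
 =1+\frac{\beta^2}8+O(\beta^4).
\end{equation}

The curve $\gamma_-$ is now closed, and
$\gamma_+(u)=\gamma_-(u+\sigma)$. The tangent angle $\varphi-\alpha$ of
$\gamma_-$ differs from $\Theta u/T$ by a periodic function of oscillation
$O(\beta)$. After scaling to perimeter $2\pi$, the curve is therefore
within $O(\beta)$ of the unit circle in $C^1$. Its chords subtend arcs of
length $2\theta$, with $\theta$ close to $I$. For small $\beta_0$ the
curve is thus simple and star-shaped, and the line of each chord crosses
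it transversally at the two ends only. Proposition~\ref{prop:floats}
shows that the enclosed body $K$ floats in every position. For $\beta>0$
its curvature has least period $T$, which proves~(1).

By \eqref{eq:dets} and the first closing condition,
\[
 |K|=\frac{pT\av U}{2\tau\sin a}
    =\frac{\pi\av U}{\tau^2\sin a\,\av{\sin\alpha}} .
\]
The area of the cap is
$\frac12\int_u^{u+\sigma}\det(\gamma_-,\dot\gamma_-)
-\frac12\det(\gamma_-,\gamma_+)$. It is constant, so it equals its mean,
which is $\theta|K|/\pi-\av W/(\tau^2\sin a)$. Hence
\[
 \pi\rho=\theta-\frac{\av W\av{\sin\alpha}}{\av U}=\pi\rho_0(\theta)+\Xi .
\]
Since $\pi\rho_0'(\theta)=2\sin^2\theta$, we have
$\theta_\rho=\theta+\Xi/(2\sin^2\theta)+O(\Xi^2)$. By
Lemma~\ref{lem:defect}, the difference $\theta_\rho-\theta$ is
$\epsilon^2\beta^3$ times an analytic function of $(\beta,\theta_*)$, up
to $O(\epsilon^3)$. This proves \eqref{eq:window}.
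\end{proof}

The factor $2\mathbb E-\mathbb K$ in \eqref{eq:f} vanishes at the
figure-eight elastica, the endpoint of the zero-area graph
of~\cite{Kobayashi}. Our bodies stay far from that point. We use only
the fact that $f$ and $g$ are not constant.

For an integer $d\ge1$, define $\Lambda_d(\theta)$ in the same way as
$\Lambda(\theta)$, with $p$ restricted to multiples of $d$.

\begin{theorem}[Prescribed density]\label{thm:prescribed}
Let $\theta_0\in(0,\pi/2)$, and suppose that $\Lambda_d(\theta_0)$ meets
$(1,1+\delta)$ for every $\delta>0$. Then for every $\beta_1>0$ there are
infinitely many multiples $p$ of $d$ for which some body $K_{p,j}(\beta)$
with $0<\beta<\beta_1$ has density exactly $\rho_0(\theta_0)$.
\end{theorem}

\begin{proof}
Take $I$ with $\theta_0$ in its interior. After decreasing $\beta_1$ we
have $\beta_1\le\beta_0$ and $g(\beta_1,\theta_0)>1=g(0,\theta_0)$.
Choose $l\in\Lambda_d(\theta_0)$ strictly between these two values, and a
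sequence of pairs $(p,j)$ along which \eqref{eq:Lambda} tends to $l$.
Then $\theta_*\to\theta_0$, and \eqref{eq:window} gives
\[
 p^2\tan\theta_0\,(\theta_\rho-\theta_0)\longrightarrow
 l-g(\beta,\theta_0).
\]
The limit is positive at $\beta=0$ and negative at $\beta=\beta_1$. For
all large $p$ in the sequence, the intermediate value theorem yields
$\beta\in(0,\beta_1)$ with $\theta_\rho=\theta_0$.
\end{proof}

Bodies with different $p$ are not similar, and letting $\beta_1\to0$
gives convergence to the disc. It remains to see how often the hypothesis
holds. The following statement is of Khintchine type~\cite{Khinchin}.
We include a proof because of the parity and sign conditions.

\begin{lemma}[Almost every angle]\label{lem:almost-every}
For $\theta$ in a residual subset of $(0,\pi/2)$ of full measure,
$\Lambda_d(\theta)\supset(0,\infty)$ for every $d$.
\end{lemma}

\begin{proof}
Fix $d$. For $0<\delta\le1$, let $E_\delta$ be the open set of real
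numbers $x$ such that
\[
 0<\frac rq-x<\frac\delta{q^2}
\]
for some reduced fraction $r/q$ with $2d\mid q$.

Let $V$ be an interval. For given $q$, the middle half of $V$ contains
$\frac12\phi(q)|V|+O(\sqrt q)$ reduced fractions $r/q$, where $\phi$ is
Euler's function. We have $\phi(2dn)\ge\phi(n)$ and
$\sum_{n\le N}\phi(n)\sim3N^2/\pi^2$. So for large $Q$ the middle half
contains at least $c_dQ^2|V|$ such fractions with $2d\mid q$ and $q\le Q$,
where $c_d>0$ depends only on $d$. The intervals
$(r/q-\delta/Q^2,\,r/q)$ are disjoint and lie in $E_\delta\cap V$. Thus
$|E_\delta\cap V|\ge c_d\delta|V|$ for every $V$. It follows that
$E_\delta$ is dense and, by Lebesgue's density theorem, has full measure.

Now let $\theta/\pi$ belong to $E_{1/n}$ for all $n$. Then there are
fractions as above for which
\[
 \eta=\frac{q^2}4\tan\theta\,\Bigl(\frac{\pi r}q-\theta\Bigr)
\]
is positive and tends to zero. Each $r$ is odd. For odd $n$ put $p=nq/2$
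and $2j+1=nr$. Then $d\mid p$, and \eqref{eq:Lambda} equals $n^2\eta$.
Given $l>0$, take for $n$ an odd integer nearest to $\sqrt{l/\eta}$. Then
$n^2\eta\to l$ and $p\to\infty$. Intersecting over all $d$ completes the
proof.
\end{proof}

The map $\rho_0$ is a diffeomorphism onto $(0,1/2)$, so parts~(1) and~(2)
of Theorem~\ref{thm:main-flat} follow. The proof also gives explicit
densities, such as $\rho_0(\theta)$ with
$\theta=\pi\sum_{n\ge2}(-1)^n2^{-n!}$.

\subsection{Closed floating bodies in the sphere and the hyperbolic plane}

We measure the size of a disc of radius $R$ in $\Sigma_\kappa$ by the
scale-invariant number
\[
 \chi=\kappa\,S(R)^2/C(R)^2 .
\]
It equals $\tan^2R$ for $\kappa=1$ and $-\tanh^2R$ for $\kappa=-1$. Let
$\rho_\chi(\theta)$ be the fraction of the area of this disc that is cut
off by a chord of central angle $2\theta$. At $\chi=0$ this agrees with
\eqref{eq:rho0}.

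\begin{lemma}[Dependence of the density on the size]\label{lem:size}
For $0<\theta<\pi/2$ and $\chi>-1$, the function $\rho_\chi(\theta)$ is
continuous and strictly decreasing in $\chi$. For fixed $\chi$ it
increases from $0$ to $1/2$.
\end{lemma}

\begin{proof}
Project the quadric centrally to the tangent plane at the center of the
disc, and scale the image to the unit disc. Chords remain straight, and
the area element is proportional to $(1+\chi r^2)^{-3/2}$ times the
Euclidean one. The fraction of the circle of radius $r$ that lies in the
cap is a nonconstant, nondecreasing function of $r$. Its weighted mean is
$\rho_\chi(\theta)$. Increasing $\chi$ multiplies the weight by a strictly
decreasing function of $r$. By Chebyshev's integral inequality, this
strictly lowers the mean. The other assertions are immediate.
\end{proof}

We use new parameters $(\nu,\theta,\chi)$, where $0<\nu<1/2$,
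$0<\theta<\pi$ and $1+\chi>\nu^2$. They determine $(\tau,a,\kappa)$ by
\begin{equation}\label{eq:parameters}
 k_0=\frac{\nu}{\sqrt{1+\chi-\nu^2}},\qquad
 \cot a=\sqrt{1+\chi}\,\cot\theta,\qquad
 \tau=\frac{k_0}{\sin a},\qquad \kappa=\chi k_0^2 .
\end{equation}
Then $\Omega^2=1+k_0^2$, and
\begin{equation}\label{eq:relations}
 \sqrt{k_0^2+\kappa}=\nu\Omega,\qquad \tau\cos a=\nu\Omega\cot\theta .
\end{equation}
In particular $\tau^2+\kappa>0$. Throughout, $\chi$ ranges over a compact
interval not containing $0$, and we rescale to curvature $\pm1$ when
comparing curves.

\begin{lemma}[Closing data at zero amplitude]\label{lem:zero-amplitude}
At $\beta=0$, both ends of the chord run along the boundary of a disc of
size $\chi$, the chord has central angle $2\theta$, and
\begin{equation}\label{eq:curved-data}
 \Theta=2\pi\nu,\qquad
 \Phi=2\theta-(2j+1)\pi\nu+2\nu\arctan(\nu\cot\theta).
\end{equation}
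\end{lemma}

\begin{proof}
A circle of geodesic curvature $k_0$ has $S(R)=1/(\nu\Omega)$ and
$C(R)=(1+\chi)^{-1/2}$, so its size is $\chi$. Rotate a chord of central
angle $2\theta$ about the center, with the ends moving at unit speed.
This is a motion \eqref{eq:chord} with constant $\alpha$. The right
triangle formed by the center, the midpoint and one end gives
$\cot\alpha=\cot\theta/C(R)$, so $\alpha=a$. By \eqref{eq:kpm}, the
length of the chord corresponds to the value $k_0/\sin a=\tau$. This is
therefore the motion with $\beta=0$.

Its angular speed is $\nu\Omega$. Hence $\Theta=\nu\Omega T$ and
$\Phi=2\theta-\nu\Omega\sigma$. Now use \eqref{eq:shift},
\eqref{eq:linear} and \eqref{eq:relations}.
\end{proof}

The size $\chi$ has disappeared from \eqref{eq:curved-data}. Moreover,
\begin{equation}\label{eq:transversal}
 \partial_\theta\Phi=\frac{2(1-\nu^2)}{1+\nu^2\cot^2\theta}>0 .
\end{equation}
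For $\nu=1/p$ and $1\le j<(p-1)/2$, the function $\Phi$ is negative near
$\theta=0$ and positive at $\theta=\pi/2$. So it has a unique zero
$\theta_{p,j}\in(0,\pi/2)$, which lies within $\pi/(2p)$ of
$(2j+1)\pi/(2p)$.

\begin{theorem}[Every density at every size]\label{thm:curved}
Let $\chi_0>-1$, $\chi_0\ne0$ and $0<\rho<1$. The disc of size $\chi_0$ is
a $C^\infty$ limit of noncircular, real-analytic, strictly convex bodies
that float in every position at density $\rho$.
\end{theorem}

\begin{proof}
We may assume $\rho\le1/2$. Suppose first that $\rho<1/2$, and define
$\theta_0$ by $\rho_{\chi_0}(\theta_0)=\rho$. Let $[\chi_1,\chi_2]$ be a
short interval with $\chi_0$ in its interior. By Lemma~\ref{lem:size} we
can choose a large $p$, with $1+\chi_1>p^{-2}$, and a root $\theta_{p,j}$
so close to $\theta_0$ that
\begin{equation}\label{eq:bracket}
 \rho_{\chi_2}(\theta_{p,j})<\rho<\rho_{\chi_1}(\theta_{p,j}).
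\end{equation}

At $\beta=0$, the pair $(\nu,\theta)=(1/p,\theta_{p,j})$ solves
\eqref{eq:closing} for every $\chi\in[\chi_1,\chi_2]$. Near these points
$\mathcal M$ remains a rotation, and $\Theta$ and $\Phi$ are smooth. By
\eqref{eq:curved-data} and \eqref{eq:transversal}, their Jacobian in
$(\nu,\theta)$ is triangular and invertible. The implicit function theorem
and compactness give solutions depending continuously on $(\chi,\beta)$,
for all $\chi\in[\chi_1,\chi_2]$ and all small $\beta$.

The resulting curves are closed and analytic. As $\beta\to0$ they converge
in $C^\infty$, uniformly in $\chi$, to the circle of size $\chi$ traversed
once. For small $\beta>0$ they therefore bound strictly convex bodies,
which are not discs because their curvature is not constant. These bodies
float in every position by Proposition~\ref{prop:floats}. Their density is
continuous in $(\chi,\beta)$ and equals $\rho_\chi(\theta_{p,j})$ at
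$\beta=0$. By \eqref{eq:bracket}, for each small $\beta>0$ it equals $\rho$
at some $\chi\in(\chi_1,\chi_2)$. Shrinking the interval, and taking
$\beta$ small enough each time, gives the required sequence.

For $\rho=1/2$, fix $\chi=\chi_0$ and $\theta=\pi/2$, so that $a=\pi/2$.
Take a large odd $p$ and $j=(p-1)/2$. Equation \eqref{eq:angle} is now odd
in $\alpha-\pi/2$. Hence $\alpha(u+T/2)=\pi-\alpha(u)$, $u_\pm=0$ and
$\sigma=pT/2$. For small $\beta$, solve $\Theta=2\pi/p$ for $\nu$.

The reversed chord $(m,-e)$ at time $u+\sigma$ satisfies \eqref{eq:chord}
with the angle $\pi-\alpha(u+\sigma)=\alpha(u)$. Consequently
$\gamma_\pm(u)=\mathcal G\gamma_\mp(u+\sigma)$ for both signs. Since the
motion has period $2\sigma$, this gives $\mathcal G^2=\mathrm{id}$. But
$\Phi$ is close to $0$ by \eqref{eq:curved-data}, so
$\mathcal G=\mathrm{id}$. As before we obtain a noncircular strictly
convex floating body close to the disc. Each of its water lines occurs
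with both orientations, so its density is $1/2$.
\end{proof}

\section{Densities at which the disc is isolated}

We return to the plane and prove part~(3) of Theorem~\ref{thm:main-flat}.
Put
\[
 \mu_n(\theta)=n\cos n\theta-\cot\theta\sin n\theta .
\]
Fix $\theta_0\in(0,\pi/2)$. In this section $K$ floats in every position at
density $\rho_0(\theta_0)$, and the implied constants depend only on
$\theta_0$. We normalize the boundary $\gamma(s)$ to have unit speed and
length $2\pi$, and assume that it is within a small distance $\varepsilon$
of $e^{is}$ in $C^1$. The two-point condition then holds, and
Lemma~\ref{lem:converse} applies with
\[
 \theta=\theta_0+O(\varepsilon),\quad \ell=\sin\theta+O(\varepsilon),\quad
 \alpha=\theta+O(\varepsilon),\quad
 \varphi'=\frac{\sin\alpha}\ell=1+O(\varepsilon).
\]

Let $w=|\gamma|^2$, $\bar w=\av w$ and $\tilde w=w-\bar w$. Moving the
origin to a point $c$ changes the first Fourier coefficient of $w$ by a
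real-linear function of $c$ that is close to $-\bar c$. After a
translation of size $O(\varepsilon)$ we may therefore assume that
$\widehat w_{\pm1}=0$. Both $\tilde w$ and $w'$ are $O(\varepsilon)$.
Write $w_\pm(s)=w(s\pm\theta)$, and let $\|\cdot\|$ be the $L^2$ norm.

With $x=m\cdot e$ and $h=\det(m,e)$, equation \eqref{eq:chord} gives
\begin{equation}\label{eq:xh}
 x'=\cos\alpha-h\varphi',\qquad h'=x\varphi',\qquad
 w_\pm=x^2+h^2+\ell^2\pm2\ell x .
\end{equation}
Hence $w$ satisfies the linear equation
\begin{equation}\label{eq:w}
 (w_++w_-)'=\frac{\cos\alpha}{\ell}\,(w_+-w_-).
\end{equation}
Its small divisors depend on the unknown angle $\theta$, whereas the
density prescribes $\theta_0$. The main step is to compare these angles
using only the $L^2$ norm of $\tilde w$.

\begin{lemma}[Area against perimeter]\label{lem:compare}
We have $\theta-\theta_0=O(\|\tilde w\|^2)$.
\end{lemma}

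\begin{proof}
Let $\psi=\arg\gamma$, so that $\psi'=1+O(\varepsilon)$. Consider the
triangle with vertices $0$ and $\gamma(s\pm\theta)$. Its area $\Delta$
and its angle $\Psi=\psi(s+\theta)-\psi(s-\theta)$ at the origin are smooth
symmetric functions of $(w_+,w_-)$. When $w_+=w_-=y$ they are
\[
 \Delta=\ell\sqrt{y-\ell^2},\qquad \Psi=2\arcsin(\ell/\sqrt y).
\]
Define $\theta_1$ by $\ell=\sqrt{\bar w}\sin\theta_1$. Expand about
$(\bar w,\bar w)$ and take means. The linear terms drop out, and
$\av\Psi=2\theta$. This gives
\begin{equation}\label{eq:triangle}
 \theta=\theta_1+O(\|\tilde w\|^2),\qquad
 \av\Delta=\bar w\sin\theta\cos\theta+O(\|\tilde w\|^2).
\end{equation}
The constant area $A$ of the cap satisfies
\begin{equation}\label{eq:cap}
 2A=\int_{s-\theta}^{s+\theta}w\,d\psi-2\Delta
   =H(s)+\bar w\Psi-2\Delta,\qquad
 H(s)=\int_{s-\theta}^{s+\theta}\tilde w\,d\psi .
\end{equation}
The mean of the first equality is $A=\theta|K|/\pi-\av\Delta$. By
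\eqref{eq:triangle}, it suffices to prove that
\begin{equation}\label{eq:total-area}
 |K|=\pi\bar w+O(\|\tilde w\|^2),
\end{equation}
for then $\rho_0(\theta_0)=A/|K|=\rho_0(\theta)+O(\|\tilde w\|^2)$.

Add the area integrals of the two ends of the chord. By \eqref{eq:xh} and
integration by parts,
\begin{equation}\label{eq:holditch}
 2|K|=\oint(h\cos\alpha+\ell\sin\alpha)\,ds
 =\oint(h^2-x^2+\ell^2)\,d\varphi
 =\oint\Bigl(\frac{w_++w_-}2-2x^2\Bigr)d\varphi .
\end{equation}
Here $x=(\tilde w_+-\tilde w_-)/(4\ell)$. Thus \eqref{eq:total-area}
reduces to
\begin{equation}\label{eq:correlation}
 \oint(\tilde w_++\tilde w_-)\,d\varphi=O(\|\tilde w\|^2).
\end{equation}

To prove this, we integrate $H$ against $d\varphi-ds$, a measure of total
mass zero, in two ways. Expanding $2\Delta-\bar w\Psi$ in \eqref{eq:cap}
gives
\[
 H=\mathrm{const}+\tan\theta_1\,(\tilde w_++\tilde w_-)
 +O(\tilde w_+^2+\tilde w_-^2).
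\]
So the integral is $\tan\theta_1$ times the left side of
\eqref{eq:correlation}, up to $O(\|\tilde w\|^2)$. By Fubini's theorem it
also equals
\[
 \oint\tilde w(s)\,\bigl[\varphi(s+\theta)-\varphi(s-\theta)-2\theta\bigr]
 \,d\psi(s).
\]
Now $\varphi(s+\theta)-\varphi(s-\theta)$ is the exterior angle between the
two chords that meet at $\gamma(s)$. It is a smooth function of $w(s)$ and
$w(s\pm2\theta)$, and it equals $2\theta_1$ when all three values are
$\bar w$. By \eqref{eq:triangle}, the bracket has $L^2$ norm
$O(\|\tilde w\|)$. The last integral is therefore $O(\|\tilde w\|^2)$,
which proves \eqref{eq:correlation}.
\end{proof}

\begin{theorem}[Isolation of the disc]\label{thm:isolated}
If $\mu=\inf_{n\ge2}|\mu_n(\theta_0)|$ is positive and $\varepsilon$ is
sufficiently small, then $K$ is a disc.
\end{theorem}

\begin{proof}
Since $\cos\alpha/\ell=\cot\theta+O(\varepsilon)$, equation \eqref{eq:w}
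gives
\[
 2i\mu_n(\theta)\,\widehat w_n=\widehat F_n,\qquad
 \|F\|=O(\varepsilon\|\tilde w\|).
\]
Near $\theta_0$ we have $\mu_n'=O(n^2)$. For a small constant $c>0$, it
follows that $|\mu_n(\theta)|\ge\mu/2$ whenever
\[
 2\le|n|\le N:=c\,|\theta-\theta_0|^{-1/2},
\]
where $N=\infty$ if $\theta=\theta_0$. These frequencies contribute
$O(\varepsilon\|\tilde w\|)$ to the norm of $\tilde w$. The frequencies
$|n|\le1$ are absent. By Lemma~\ref{lem:compare}, the frequencies $|n|>N$
contribute at most
\[
 \|w'\|/N=O\bigl(\varepsilon|\theta-\theta_0|^{1/2}\bigr)
 =O(\varepsilon\|\tilde w\|).
\]
Thus $\|\tilde w\|=O(\varepsilon\|\tilde w\|)$, and $|\gamma|$ is constant
when $\varepsilon$ is small.
\end{proof}

\begin{corollary}[Rational angles]\label{cor:rational}
The hypothesis of Theorem~\ref{thm:isolated} holds if
$1\notin\Lambda(\theta_0)$ and $\tan n\theta_0\ne n\tan\theta_0$ for all
$n\ge2$. Both conditions hold if $\theta_0/\pi$ is rational.
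\end{corollary}

\begin{proof}
The second condition says that $\mu_n(\theta_0)\ne0$ for all $n\ge2$. If
the infimum is zero, then $\mu_p(\theta_0)\to0$ along a sequence
$p\to\infty$. Choose $j$ so that $y=(j+\frac12)\pi-p\theta_0$ lies in
$[-\pi/2,\pi/2]$. Then
\[
 \mu_p(\theta_0)=(-1)^j\,(p\sin y-\cot\theta_0\cos y).
\]
Hence $y\to0$ and $py\to\cot\theta_0$, which means that
$1\in\Lambda(\theta_0)$.

If $\theta_0/\pi$ is rational, then $y$ takes only finitely many values in
any bounded interval. So $py$ has no finite limit other than $0$, and
$\Lambda(\theta_0)\subset\{0\}$. Cyr's theorem~\cite{Cyr} states that
$\tan n\pi r\ne n\tan\pi r$ for all $n\ge2$ and all rational
$r\in(0,1)\setminus\{1/2\}$. This is the second condition.
\end{proof}

\section{Prescribed area and prescribed perimeter}

Theorem~\ref{thm:main-flat} remains true if one prescribes the perimetral
density $\theta/\pi$ in place of the density $\rho_0(\theta)$. For
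existence, use \eqref{eq:window-arc} instead of \eqref{eq:window} in the
proof of Theorem~\ref{thm:prescribed}. For isolation one has
$\theta=\theta_0$, and Lemma~\ref{lem:compare} is not needed. In the
terminology of~\cite{Tabachnikov}, almost every number in $(0,1)$ is thus
the rotation number of infinitely many nonsimilar embedded bicycle curves,
not necessarily convex.

On a curved surface the two problems separate. The angles $\theta_{p,j}$
are the Euclidean ones at every size, while the area cut off at these
angles changes with the size. Theorem~\ref{thm:main-curved} rests on this
difference and makes no claim about prescribed perimetral density.

\subsection*{Scope and outlook}
In the Euclidean plane we have not solved the existence problem for convex
bodies of prescribed density. Since $k_-(0)=\tau\sin a-\beta$, convexity of
$K_{p,j}(\beta)$ forces $\beta=O(1/p)$, whereas
Theorem~\ref{thm:prescribed} uses amplitudes of fixed size.
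Theorem~\ref{thm:isolated} is local, and does not exclude bodies far from
the disc at rational angles. Parts~(1) and~(3) of
Theorem~\ref{thm:main-flat} leave undecided a null set of angles, each of
which either solves $\tan n\theta=n\tan\theta$ for some $n\ge2$ or has
$1\in\Lambda(\theta)$ without accumulation from above. Finally, the
construction depends on the equation \eqref{eq:elastica} and is confined
to dimension two.

\end{document}
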